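\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[The precise form of the defect relation]{The precise form of the defect relation for entire functions of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an entire function and let $\delta(a,f)$ be the Nevanlinna deficiency of $a\in\C$. The second fundamental theorem gives $\sum_a\delta(a,f)\le1$. When $f$ has finite order the deficiencies obey a further restriction, whose exact strength has been in question since Arakelyan's work of 1966. We identify it in terms of the universal integral means spectrum $B(t)$ of conformal mappings. Let $\alpha_0$ be the root in $(0,1)$ of
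\[
B(1+\alpha)=2\alpha .
\]
Known estimates for $B$ give $0.129<\alpha_0<0.316$.

The first main result is that $\sum_a\delta(a,f)^\alpha<\infty$ for every $\alpha>\alpha_0$ and every entire function of finite lower order.

The second main result is the converse. If $\sum\delta_j<1$ and $\sum\delta_j^\alpha<\infty$ for some $\alpha<\alpha_0$, then some entire function of finite order has exactly the deficiencies $\delta_j$, at arbitrarily prescribed values. This solves the inverse problem for entire functions of finite order, except for sequences whose exponent of convergence equals $\alpha_0$.

The third main result is that $\alpha_0$ is critical for each order greater than $1/2$. For Petrenko's deviations the critical exponent is $B(1)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We begin by fixing notation. $D(p,r)$ is an open Euclidean disc, $\C^*=\C\setminus\{0\}$, and $x^{\pm}=\max(\pm x,0)$. For a nonconstant entire function $f$, $M(r,f)$ is the maximum modulus, and
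\[
T(r,f)=\frac1{2\pi}\int_0^{2\pi}\log^+|f(re^{i\theta})|\,d\theta,\qquad
m(r,a,f)=\frac1{2\pi}\int_0^{2\pi}\log^+\frac{1}{|f(re^{i\theta})-a|}\,d\theta .
\]
The order and the lower order of $f$ are the upper and lower limits of $\log T(r,f)/\log r$.

\begin{definition}
The \emph{deficiency} and the \emph{deviation} of $a\in\C$ are
\[
\delta(a,f)=\liminf_{r\to\infty}\frac{m(r,a,f)}{T(r,f)},\qquad
\beta(a,f)=\liminf_{r\to\infty}\frac{\max_{|z|=r}\log^+\frac1{|f(z)-a|}}{T(r,f)} .
\]
\end{definition}

The second fundamental theorem has a covering form and an integrated form. In the first, $\Sigma$ is a simply connected covering surface of the unit sphere, with area $A(\Sigma)$, boundary length $L(\partial\Sigma)$, and $\overline n(\Sigma,E_q)$ distinct interior points over a set $E_q$.

\medskip
\noindent\textbf{Theorem A.} (Ahlfors \cite{Ah}) \emph{To each set $E_q$ of $q\ge3$ points there corresponds a constant $h$ with
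$(q-2)A(\Sigma)\le4\pi\overline n(\Sigma,E_q)+hL(\partial\Sigma)$ for all $\Sigma$.}
\medskip

Zhang \cite{Z1,Z2} made this form precise by identifying the least admissible $h$. The integrated form, due to Nevanlinna, yields the defect relation, which for entire functions reads
\begin{equation}\label{def}
\sum_{a\in\C}\delta(a,f)\le1 .
\end{equation}
To make this form precise is to say which sequences of deficiencies actually occur. This is Nevanlinna's inverse problem. With no restriction on growth, every sequence allowed by the defect relation occurs, by Fuchs and Hayman for entire functions \cite[Ch.~4]{Ha} and by Drasin for meromorphic functions \cite{Dr}. For meromorphic functions of finite order there is one more condition.

\medskip
\noindent\textbf{Theorem B.} (Weitsman \cite{We}, Eremenko \cite{E1}) \emph{A meromorphic function of finite order satisfies $\sum\delta(a,f)^{1/3}<\infty$. Conversely, if $0<\delta_j<1$, $\sum\delta_j<2$ and $\sum\delta_j^{1/3}<\infty$, then some meromorphic function of finite order has exactly these deficiencies, at prescribed values.}
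\medskip

The remaining case is that of entire functions of finite order. Equality in \eqref{def} forces the order to be an integer $\rho$ and all deficiencies to be multiples of $1/\rho$ \cite{Pf,EF}, so the question concerns $\sum\delta<1$. Arakelyan \cite{Ar} showed that there can be infinitely many deficient values, and conjectured that $\sum1/\log(e/\delta)<\infty$. The strongest results known to us in the two directions are the following. The second disproved that conjecture.

\medskip
\noindent\textbf{Theorem C.} (Lewis and Wu \cite{LW}) \emph{There is an absolute constant $\varepsilon_0>0$ such that $\sum\delta(a,f)^{1/3-\varepsilon_0}<\infty$ for all entire functions of finite order.}

\medskip
\noindent\textbf{Theorem D.} (Eremenko \cite{E2}) \emph{For each $\rho>1/2$ there is an entire function of order $\rho$ with distinct values $a_j$ such that $\delta(a_j,f)\ge c^{\,j}$ for all $j$, where $0<c<1$.}
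\medskip

These theorems leave the whole range between power decay and geometric decay undecided; see \cite[Problem 1.6 and its update]{HL} and the appendix of \cite{GO}. Our aim is to locate the threshold.

The length term of Theorem A suggests where to look. For a polynomial of degree $n$, restricted to $|z|\le r$, the average of $L(\partial\Sigma)$ over $0<r<1$ is $O(\sqrt n)$. Littlewood conjectured a smaller exponent. Lewis and Wu proved this together with Theorem C, and Beliaev and Smirnov \cite{BS1} related the optimal exponent to the value at $t=1$ of the following function.

\begin{definition}
Let $\mathcal U$ be the class of univalent functions $\varphi(\zeta)=\zeta+O(1/\zeta)$ in $|\zeta|>1$. The \emph{universal integral means spectrum} is
\[
B(t)=\limsup_{R\to1+}\frac{\log\sup_{\varphi\in\mathcal U}\int_0^{2\pi}|\varphi'(Re^{i\theta})|^t\,d\theta}{\log\frac1{R-1}},\qquad 0\le t\le2 .
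\]
We write $\Pi(t)=B(t)+1-t$. We let $\alpha_0$ be the unique root in $(0,1)$ of $B(1+\alpha)=2\alpha$; see Lemma \ref{B}.
\end{definition}

The first main result is the necessary condition.

\begin{theorem}\label{main1}
Let $f$ be a nonconstant entire function of finite lower order. Then
\[
\sum_{a\in\C}\delta(a,f)^\alpha<\infty\qquad\text{for every }\alpha>\alpha_0 .
\]
\end{theorem}

The second main result is the sufficient condition.

\begin{theorem}\label{main2}
Let $\{a_j\}$ be a finite or infinite sequence of distinct complex numbers, and let $\delta_j>0$ satisfy
\[
\sum_j\delta_j<1,\qquad \sum_j\delta_j^\alpha<\infty\quad\text{for some }0<\alpha<\alpha_0 .
\]
Then there is an entire function $f$ of finite order with $\delta(a_j,f)=\delta_j$ for all $j$, and $\delta(a,f)=0$ for all other $a\in\C$.
\end{theorem}

Entire functions of order at most $1/2$ have no finite deficient values. The third main result shows that $\alpha_0$ is critical for every larger order.

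\begin{theorem}\label{main3}
Let $\rho>1/2$ and $0<\alpha<\alpha_0$. There is $c>0$ such that, whenever $0<\delta_j\le cj^{-1/\alpha}$ and the $a_j$ are distinct, the conclusion of Theorem \ref{main2} holds with a function of order $\rho$. In particular, some entire function of order $\rho$ has $\sum\delta(a,f)^\alpha=\infty$.
\end{theorem}

The same proofs apply to deviations. For meromorphic functions Eremenko obtained the exponent $1/2$; see the appendix of \cite{GO}.

\begin{theorem}\label{main4}
(i) If $f$ is a nonconstant entire function of finite lower order, then $\sum_{a\in\C}\beta(a,f)^\alpha<\infty$ for every $\alpha>B(1)$.

(ii) If $\rho>1/2$, $0<\alpha<B(1)$ and the $a_j$ are distinct, then some entire function of order $\rho$ has $\beta(a_j,f)\ge cj^{-1/\alpha}$ for all $j$, with $c>0$.
\end{theorem}

\begin{remark}
It is known that $0.23<B(1)\le0.46$ \cite{BS2,HS}. (For $t=1$ the supremum and the limit in the definition of $B$ can be interchanged \cite{CJ}.) By Lemma \ref{B},
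\[
0.23(1+\alpha_0)\le2\alpha_0\le0.46(1-\alpha_0)+\alpha_0,\qquad\text{so}\qquad 0.129<\alpha_0<0.316 .
\]
Thus $\sum\delta^{0.316}$ always converges, while $\sum\delta^{1/8}$ may diverge. Replacing $B(t)$ by its trivial upper bound $t/2$ turns $\alpha_0$ and $B(1)$ into the meromorphic exponents $1/3$ and $1/2$.

Two things are not settled here. We do not decide the endpoint $\alpha=\alpha_0$. We also do not compute $\alpha_0$, since $B$ itself is not known. If $B(t)=t^2/4$ on $[1,2]$, as proposed in \cite{Kr}, then $\alpha_0=3-2\sqrt2$.
\end{remark}

Several ideas in the proofs come from earlier work. The function $\Pi$ is Makarov's packing spectrum \cite{Ma}. In Section \ref{S3} we pass from disconnected to connected sets by the wringing deformation of Branner and Hubbard \cite{BH} and a maximum principle, as in \cite{BMS} for Julia sets and, in a related form, in \cite{EH} for lemniscates. Bounded regions on which $f$ is nearly constant, placed so as to meet every circle, are Arakelyan's device \cite{Ar}. Prescribing them through a self-similar subharmonic function is Eremenko's \cite{E2}. What we add is to take these regions from a nearly extremal conformal map, to spread them over all circles by Kaufman's projection argument \cite{Ka}, and to nest them along a tree.

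\section{Elementary properties and quoted results}

The letters $c,C$ denote positive constants that may change from line to line. Unless stated otherwise they depend only on the exponents $t,s,\alpha,\rho$. We use Koebe's covering, growth and distortion theorems freely, as well as the classical bounds
\begin{equation}\label{dist}
1-|\zeta|^{-2}\le|\varphi'(\zeta)|\le(1-|\zeta|^{-2})^{-1},\qquad\varphi\in\mathcal U .
\end{equation}

\begin{lemma}\label{B}
The function $B$ is nonnegative, continuous and convex. Moreover $B(2)\le1$, and $B(t)\ge tB(1)$ for $t\ge1$. The function $B(1+\alpha)-2\alpha$ has exactly one zero $\alpha_0$ in $(0,1)$. It is positive on $[0,\alpha_0)$ and negative on $(\alpha_0,1]$.
\end{lemma}

\begin{proof}
The identity map gives $B\ge0$, and \eqref{dist} gives $|B(t)-B(t')|\le|t-t'|$. H\"older's inequality gives convexity and $B(t)\ge tB(1)$. The area theorem gives $B(2)\le1$. Finally, $B(1+\alpha)-2\alpha$ is convex, negative at $1$, and positive at $0$ because $B(1)>0$ \cite{BS2}.
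\end{proof}

\begin{lemma}\label{min}
Let $F$ be analytic on $\overline{D(z^*,3\varrho)}$, with $\log|F|\le M$ there and $|F(z^*)|\ge1$. Then $F$ has at most $3M$ zeros $y$ in $D(z^*,2\varrho)$, and
\[
-\log|F(z)|\le2M+\sum_y\log\frac{3\varrho}{|z-y|},\qquad z\in D(z^*,\varrho).
\]
\end{lemma}

\begin{proof}
Jensen's formula bounds the number of zeros by $M/\log(3/2)$. Let $P$ be the Poisson integral of $\log|F|$ in $D(z^*,2\varrho)$. Then $M-P\ge0$ and $M-P(z^*)\le M$. Harnack's inequality gives $P\ge-2M$ on $D(z^*,\varrho)$. Now apply the Poisson--Jensen formula.
\end{proof}

We shall also use the following published results.

\smallskip
\textbf{(F1)} (Hardy and Littlewood; see \cite[\S9, Lemma 2]{FS}, whose proof uses only the sub-mean value property.) If $g\ge0$ is subharmonic in $D(y,R)$ and $s>0$, then $g(y)^s\le C_sR^{-2}\int_{D(y,R)}g^s\,dA$.

\textbf{(F2)} (Ahlfors and Bers \cite{AB}.) Let $\mu_\lambda$ be Beltrami coefficients with $\|\mu_\lambda\|_\infty<1$, supported in a fixed compact set and holomorphic in $\lambda$. The quasiconformal homeomorphism $z+O(1/z)$ of $\C$ with coefficient $\mu_\lambda$ depends holomorphically on $\lambda$.

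\textbf{(F3)} (H\"ormander \cite[Theorem 4.4.2]{H1}.) If $\psi$ is subharmonic in $\C$ and $\int|G|^2e^{-2\psi}dA<\infty$, then $\partial v/\partial\bar z=G$ has a solution with $\int|v|^2e^{-2\psi}(1+|z|^2)^{-2}dA<\infty$.

\textbf{(F4)} (Yulmukhametov \cite{Yu}.) If $\psi$ is subharmonic of finite order in $\C$, there is an entire function $h$ with $\log|h(z)|=\psi(z)+O(\log|z|)$ as $z\to\infty$, outside a union of discs with finite sum of radii.

\textbf{(F5)} (\cite[Theorem 4.1.9]{H2}.) Let $w_k$ be subharmonic in a domain and locally uniformly bounded above. Either $w_k\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $w$. Along that subsequence $\limsup\max_Sw_k\le\max_Sw$ for each compact $S$.

\section{A packing inequality for harmonic measure}\label{S3}

The spectrum $B$ refers to simply connected domains. The result of this section is that it also controls the complement of a union of discs.

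\begin{proposition}\label{pack}
Let $0<t<2$ and $s>\max(\Pi(t),0)$. Let $K\subset\overline{D(0,3)}$ be a finite union of discs $\overline{D(z_k,r_k)}$ such that the discs $D(z_k,4r_k)$ are disjoint. Let $\omega_k$ be the mass that the equilibrium measure of $K$ gives to the $k$-th disc. Then $\sum_kr_k^t\omega_k^s\le C$.
\end{proposition}

\begin{proof}
Fix $w\in\{1,\frac12,\frac14,\dots\}$ and put $I=\{k:w\le\omega_k<2w\}$. It suffices to prove
\begin{equation}\label{class}
\sum_{k\in I}r_k^t\le Cw^{-s},
\end{equation}
for we can then apply \eqref{class} with a slightly smaller $s$ and sum over $w$.

Let $G$ be the Green function of the complement of $K$ with pole at $\infty$, extended by $0$ to $K$. Then $\frac1{2\pi}\Delta G$ is the equilibrium measure, and the mean of $G$ on $|z-z_k|=2r_k$ is $\omega_k\log2$. By Harnack's inequality and the maximum principle, there is an absolute constant $C_1$ such that
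\[
G<\eta:=C_1w\quad\text{on }D(z_k,2r_k),\qquad k\in I .
\]
Fix $H>2\eta$ so large that $\{G>H\}\cup\{\infty\}$ is simply connected.

\smallskip
\textbf{Step 1. The deformation.} For $\re\lambda>0$ let $\Theta_\lambda:[0,\infty)\to\C$ be the continuous function with $\Theta_\lambda(0)=0$ and with slope $\lambda$ on $[\eta,H]$ and slope $1$ elsewhere. Let $G^*$ be a local harmonic conjugate of $G$. The Lipschitz function $\Theta_\lambda(G)+iG^*$ has Beltrami coefficient
\[
\mu_\lambda=\frac{\lambda-1}{\lambda+1}\,\frac{\overline{G_z}}{G_z}\quad\text{on }\{\eta<G<H\},\qquad \mu_\lambda=0\quad\text{elsewhere}.
\]
Let $\phi_\lambda$ be the quasiconformal homeomorphism of $\C$ with this coefficient and with
\[
\phi_\lambda(z)=e^{(\lambda-1)(H-\eta)}\bigl(z+O(1/z)\bigr).
\]
Then $(\Theta_\lambda(G)+iG^*)\circ\phi_\lambda^{-1}$ is holomorphic. Hence $G_\lambda=\re\Theta_\lambda(G)\circ\phi_\lambda^{-1}$ is the Green function of the complement of $\phi_\lambda(K)$. Near $\infty$ both $G$ and $\log|z|$ have been shifted by $(\re\lambda-1)(H-\eta)$, so
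\[
\capa\phi_\lambda(K)=\capa K\le3 .
\]

For $k\in I$ put $y_k=\phi_\lambda(z_k)$ and $d_k=r_k|\phi_\lambda'(z_k)|$. On $D(z_k,2r_k)$ the map $\phi_\lambda$ is conformal and $G_\lambda\circ\phi_\lambda=G$. Therefore
\begin{equation}\label{koebe}
D(y_k,d_k/4)\subset\phi_\lambda\bigl(\overline{D(z_k,r_k)}\bigr)\subset\overline{D(y_k,4d_k)},
\end{equation}
and the middle set has mass $\omega_k$ for $\frac1{2\pi}\Delta G_\lambda$. In particular $d_k\le4\capa K$. By (F2),
\[
S(\lambda)=\sum_{k\in I}d_k^t
\]
is a bounded continuous subharmonic function in $\re\lambda>0$. Also $S(1)$ is the left side of \eqref{class}.

\smallskip
\textbf{Step 2. The estimate on a line.} Suppose that $\re\lambda=\lambda_0:=\eta/(H-\eta)$. Then $\{G_\lambda>2\eta\}=\phi_\lambda(\{G>H\})$. Hence the complement of $E=\{G_\lambda\le2\eta\}$ in the sphere is simply connected. Its Green function is $g=(G_\lambda-2\eta)^+$, and $\gamma:=\capa E=e^{2\eta}\capa K\le C$.

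Put $b=4e^{3C_1}$. By \eqref{koebe} and Jensen's formula, the mean of $G_\lambda$ on $|y-y_k|=bd_k$ is at least $w\log(b/4)=3\eta$. So $g\ge\eta$ at some point of this circle, and (F1) gives
\begin{equation}\label{local}
\eta^sd_k^t\le Cd_k^{t-2}\int_{D(y_k,2bd_k)}g^s\,dA .
\end{equation}

Fix $y\notin E$, let $\varrho(y)=\operatorname{dist}(y,E)$, and consider the $k\in I$ with $y\in D(y_k,2bd_k)$. They satisfy $d_k\ge\varrho(y)/2b$. The discs $D(y_k,d_k/4)$ are disjoint, so at most $C$ of these $k$ have $d_k$ in any one dyadic range. Since $t<2$, the sum of $d_k^{t-2}$ over these $k$ is at most $C\varrho(y)^{t-2}$. Moreover $d_k\le4\gamma$ and $\operatorname{diam}E\le4\gamma$, so $g\le\log(8b+4)$ on every $D(y_k,2bd_k)$. Summing \eqref{local}, we get
\[
\eta^sS(\lambda)\le C\int_{0<g\le\log(8b+4)}g^s\varrho^{\,t-2}\,dA .
\]

Substitute the Riemann map $y=\gamma\varphi(\zeta)+{\rm const}$, where $\varphi\in\mathcal U$. Then $g=\log|\zeta|$ and $\varrho\ge\frac\gamma4(|\zeta|-1)|\varphi'(\zeta)|$. Thus
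\[
\eta^sS(\lambda)\le C\gamma^t\int_{1<|\zeta|<8b+4}(|\zeta|-1)^{s+t-2}|\varphi'(\zeta)|^t\,dA\le C,
\]
because $s+t-1>B(t)$.

\smallskip
\textbf{Step 3. The maximum principle.} The function $S$ is bounded and subharmonic in $\re\lambda>\lambda_0$, and $S\le Cw^{-s}$ on the boundary line. As $\lambda_0<1$, it follows that $S(1)\le Cw^{-s}$. This is \eqref{class}.
\end{proof}

Dyadic squares are taken half-open. We write $z_Q$ and $\ell(Q)$ for the centre and the side of $Q$.

\begin{corollary}\label{squares}
Let $t,s$ be as above. Let $u$ be subharmonic near $\overline{D(0,20)}$, with $0\le u\le M$ on that disc. Let $\mathcal Q$ be a family of distinct dyadic squares of side at most $1/2$, each meeting $\overline{D(0,2)}$, on which $u=0$. Put $M_u(Q)=\max\{u(z):|z-z_Q|\le32\ell(Q)\}$. Then
\[
\sum_{Q\in\mathcal Q}\ell(Q)^tM_u(Q)^s\le CM^s .
\]
\end{corollary}

\begin{proof}
Split the squares of a given side $\ell$ into a bounded number of families, in each of which the centres are at least $200\ell$ apart. For one such family let $K$ be the union of the discs $\overline{D(z_Q,\ell/4)}$, and let $G$ and $\omega_Q$ be as above.

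We have $G\ge\log(20/3)>1$ on $|z|=20$, and $u=0$ on $K$. Hence $u\le MG$ in $D(0,20)$. The mean of $G$ on $|z-z_Q|=32\ell$ is $\omega_Q\log128$, so Harnack's inequality gives $M_u(Q)\le CM\omega_Q$.

Choose $0<t'<t$ with $s>\Pi(t')$. By Proposition \ref{pack} with $t'$, the family contributes at most $CM^s\ell^{t-t'}$. Now sum over $\ell$.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main4} (i)}

We treat both statements together, with $\tau=1$ for deficiencies and $\tau=0$ for deviations. Put
\[
m^{(1)}(r,a)=m(r,a,f),\qquad m^{(0)}(r,a)=\max_{|z|=r}\log^+\frac1{|f(z)-a|},\qquad t=1+\tau\alpha .
\]
We may assume $\alpha<1$. By Lemma \ref{B}, the hypothesis on $\alpha$ says in both cases that $\alpha>\Pi(t)$. Fix $s$ with $\max(\Pi(t),0)<s<\alpha$.

Let $a_1,\dots,a_q$ be distinct. Choose $\eta\in(0,1]$ so that the discs $D(a_j,\eta)$ are disjoint, and put $A=1+\max|a_j|$. For large $R$ define
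\[
u(z)=\log^+\frac{|f(Rz)|}{A},\qquad u_j(z)=\log\frac{|f(Rz)-a_j|}{\eta},\qquad \Omega_j=\{u_j<0\}.
\]
The open sets $\Omega_j$ are disjoint, $u=0$ on each of them, and none contains $\overline{D(0,1)}$. Also $u_j^+\le u+C_0$, where $C_0=\log(2A/\eta)$.

Let $\mathcal Q_j$ consist of the maximal dyadic squares of side at most $1/2$ that lie in $\Omega_j$ and meet $\overline{D(0,2)}$. They cover $\Omega_j\cap\overline{D(0,2)}$. Take $Q\in\mathcal Q_j$, and write $\ell=\ell(Q)$ and $M_j(Q)=M_{u_j^+}(Q)$.

There is a point $z^*\notin\Omega_j$ with $|z^*-z_Q|\le7\ell$. If $\ell<1/2$ we find it in the parent of $Q$, and if $\ell=1/2$ we find it in $\overline{D(0,1)}$. Let $V_Q(r)$ be the supremum of $-u_j$ on $Q\cap\{|z|=r\}$, with $V_Q(r)=0$ if this set is empty. Lemma \ref{min}, with $\varrho=8\ell$, gives
\[
V_Q(r)\le2M_j(Q)+\sum_y\log^+\frac{24\ell}{\bigl|r-|y|\bigr|},
\]
where the sum has at most $3M_j(Q)$ terms. The function $V_Q$ is supported in an interval of length $2\ell$. Hence $\int V_Q\,dr\le C\ell M_j(Q)$, and H\"older's inequality gives
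\[
\int V_Q(r)^\alpha\,dr\le C\ell M_j(Q)^\alpha .
\]

For $1\le r\le2$ the set $Q\cap\{|z|=r\}$ has angular measure at most $C\ell$. So
\[
m^{(\tau)}(Rr,a_j)\le\log\frac1\eta+C\sum_{Q\in\mathcal Q_j}\ell(Q)^\tau V_Q(r).
\]
Since $x\mapsto x^\alpha$ is subadditive,
\begin{equation}\label{sum}
\int_1^2m^{(\tau)}(Rr,a_j)^\alpha\,dr\le\Bigl(\log\frac1\eta\Bigr)^\alpha+C\sum_{Q\in\mathcal Q_j}\ell(Q)^tM_j(Q)^\alpha .
\end{equation}

If $M_j(Q)\ge2C_0$, then $M_j(Q)\le2M_u(Q)$. In all cases, therefore,
\[
M_j(Q)^\alpha\le(2M_u(Q))^\alpha+(2C_0)^{\alpha-s}M_j(Q)^s .
\]
Apply Corollary \ref{squares} once to $u$, with the family $\bigcup_j\mathcal Q_j$ and the exponent $\alpha$. Apply it also to each $u_j^+$, with the family $\mathcal Q_j$ and the exponent $s$. With $M=\log M(20R,f)$, \eqref{sum} gives
\begin{equation}\label{finite}
\int_1^2\sum_{j=1}^qm^{(\tau)}(Rr,a_j)^\alpha\,dr\le CM^\alpha+O(M^s),\qquad R\to\infty .
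\end{equation}
Here $C$ does not depend on $q$ or on the $a_j$, although the $O$-term does.

Let $\mu$ be the lower order of $f$. There are arbitrarily large $R$ with $T(40R,f)\le40^{\mu+1}T(R,f)$, since otherwise the lower order would be at least $\mu+1$. For these $R$,
\[
M\le3T(40R,f)\le3\cdot40^{\mu+1}T(R,f).
\]
Divide \eqref{finite} by $T(R,f)^\alpha$, use $T(Rr,f)\ge T(R,f)$, and let $R\to\infty$ through these values. We obtain $\sum_{j\le q}\delta(a_j,f)^\alpha\le C\,40^{\alpha\mu}$ when $\tau=1$, and the same bound for the deviations when $\tau=0$. The values $a_1,\dots,a_q$ were arbitrary, so both statements follow. \qed

\section{Wells and blocks}

We turn to the construction. Call a function $V$ \emph{normalized} if it is continuous, nonnegative and subharmonic in $\C$, and $V\le1$ on $\overline{D(0,40)}$.

\begin{definition}
A continuous subharmonic function $U$ has a \emph{well} with centre $p$, radius $r$ and height $m>0$ if
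\[
U=0\ \text{ on }D(p,r),\qquad U\ge m\ \text{ on }|z-p|=40r .
\]
The \emph{outer disc} of the well is $\overline{D(p,40r)}$. Its \emph{shadow} is the interval $[\re p-\frac r2,\re p+\frac r2]$.

To \emph{insert} a normalized function $V$ in the well is to replace $U$, on the outer disc, by $\max\bigl(U,\,mV((z-p)/r)\bigr)$.
\end{definition}

The new function is at least $U$, and it equals $U$ on the outer circle. Hence it is continuous and subharmonic. It differs from $U$ by at most $m$, and it equals $mV((z-p)/r)$ on $D(p,r)$.

\begin{definition}
A \emph{block of type} $(J,r,m)$ is a normalized function together with finitely many wells of radius $r$ and height $m$, whose outer discs are disjoint and lie in $D(0,1)$. The wells are divided into $J$ classes, and the shadows of each class cover $[-\frac12,\frac12]$.
\end{definition}

Inserting a block of type $(J',r',m')$ in every well of a block of type $(J,r,m)$ produces a block of type $(JJ',rr',mm')$.

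Here is a first example. Let $1/r_0$ be a large multiple of $100$, let $\langle l\rangle\in\{0,\dots,199\}$ be the residue of $l$ modulo $200$, and put
\begin{equation}\label{pattern}
p_l=r_0\bigl(l/2+100\,i\,\langle l\rangle\bigr),\qquad l\in\mathbb Z .
\end{equation}
These points are at least $100r_0$ apart. They lie in a thin strip, and their set is invariant under $z\mapsto z+1$. Keep those with $|\re p_l|\le0.6$. Take a small multiple of the Green function of the complement of the corresponding discs $\overline{D(p_l,r_0)}$, and classify the wells by the parity of $l$. This is a block of some type $(2,r_0,m_0)$. By iteration,
\begin{equation}\label{aux}
\text{there are blocks of type }(2^k,r_0^k,m_0^k)\text{ for all }k\ge1 .
\end{equation}

\begin{proposition}\label{block}
Let $1\le t<2$ and $0<s<\Pi(t)$. There is a block of type $(J,r,m)$ with $J\ge3$, $m<1$ and $(J-1)r^{t-1}m^s\ge1$.
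\end{proposition}

\begin{proof}
Choose $\varepsilon>0$ with $s+2\varepsilon<\Pi(t)$. There are $R$ arbitrarily close to $1$, and $\varphi\in\mathcal U$ depending on $R$, such that
\[
\int_0^{2\pi}|\varphi'(Re^{i\theta})|^t\,d\theta\ge n^{s+2\varepsilon+t-1},\qquad n=\Bigl\lfloor\frac1{R-1}\Bigr\rfloor .
\]
Throughout the proof $n$ is large.

\smallskip
\textbf{Step 1. Wells from a conformal map.} Let $R_0$ be a large absolute constant, and put
\[
W(w)=\log^+\frac{|w(w-R_0)|}{R_0+1}.
\]
Then $W=0$ for $|w|\le1$ and for $|w-R_0|\le\frac12$. Also $W\ge1$ for $4\le|w-R_0|\le12$, and $W\le2\log^+|w|$ everywhere.

Define $U(\varphi(\zeta))=W(\zeta^n)/n$, and put $U=0$ on the set omitted by $\varphi$. That set has capacity $1$ and lies in $\overline{D(0,2)}$, and $U$ lies between $0$ and twice its Green function. So $U$ is continuous and subharmonic in $\C$, and $U(z)\le2\log(|z|+2)$.

Let $\zeta_1,\dots,\zeta_n$ be the roots of $\zeta^n=R_0$, and let $c_k=\varphi(\zeta_k)\in D(0,4)$. The $n$ branches $\varphi_k$ of $\varphi(w^{1/n})$, with $\varphi_k(R_0)=c_k$, are univalent in $D(R_0,R_0/2)$ and have disjoint images. Put
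\[
\sigma_k=|\varphi_k'(R_0)|=R_0^{1/n-1}|\varphi'(\zeta_k)|/n .
\]
As $R_0$ is large, the growth theorem gives
\[
0.9\,\sigma_k|w-R_0|\le|\varphi_k(w)-c_k|\le1.1\,\sigma_k|w-R_0|\qquad\text{for }|w-R_0|\le12 .
\]
Hence $U$ has a well with centre $c_k$, height $1/n$, and any radius in $(\sigma_k/8,\sigma_k/4]$. The outer discs of these wells are disjoint.

Each point of $|\zeta|=R$ is within distance $C/n$ of some $\zeta_k$. The distortion theorem therefore gives $\sum\sigma_k^t\ge cn^{s+2\varepsilon}$. By \eqref{dist}, $cn^{-2}\le\sigma_k\le C$, so the $\sigma_k$ occupy $O(\log n)$ dyadic ranges. We thus find $N_1$ of these wells with a common radius $r_1\ge cn^{-2}$, such that
\[
N_1r_1^t\ge n^{s+\varepsilon}.
\]
Comparing areas gives $N_1r_1^2\le C$, so $r_1\to0$ as $n\to\infty$.

\smallskip
\textbf{Step 2. A densest part.} Among closed discs with radius in $[r_1,4]$, choose $\overline{D(p,\varrho)}$ to maximize the number of these $N_1$ centres that it contains, divided by its radius. Let $N_2$ be that number, so that $N_2/\varrho\ge N_1/4$.

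Put $U_2(z)=c_0U(p+10\varrho z)$, with an absolute constant $c_0$ that makes $U_2\le1$ on $\overline{D(0,41)}$. This function has $N_2$ wells of radius $r_2=r_1/(10\varrho)$ and height $c_0/n$, with centres $c_k'\in\overline{D(0,0.1)}$. We have $N_2r_2\ge N_1r_1/40$ and $r_2\ge r_1/40$. Since $t\ge1$,
\begin{equation}\label{count}
N_2r_2^t\ge cn^{s+\varepsilon},\qquad r_2\ge cn^{-2}.
\end{equation}
As before $r_2\to0$, and \eqref{count} gives $N_2r_2\to\infty$.

By maximality, a disc of radius $x\ge r_2$ contains at most $10N_2x$ of the points $c_k'$. Summing over dyadic annuli, we get
\begin{equation}\label{energy}
\sum_{k,l}\min\Bigl(1,\frac{r_2}{|c_k'-c_l'|}\Bigr)\le CN_2^2r_2\log n .
\end{equation}

\smallskip
\textbf{Step 3. A random copy.} Move $U_2$ by $z\mapsto e^{i\theta}z+\xi$, where $\theta\in[0,2\pi]$ and $\xi\in[-0.7,0.7]$ are independent and uniformly distributed. The moved function is normalized, and the outer discs of its $N_2$ wells lie in $D(0,1)$.

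Fix $x\in[-\frac12,\frac12]$. Let $X$ be the number of moved centres whose real part differs from $x$ by less than $r_2/8$. Averaging over $\xi$ gives $\mathbb EX=N_2r_2/5.6$. If both $c_k'$ and $c_l'$ are counted, then $|\re e^{i\theta}(c_k'-c_l')|<r_2/4$. So this happens with probability at most $Cr_2\min(1,r_2/|c_k'-c_l'|)$. By \eqref{energy},
\[
\mathbb EX^2\le C(N_2r_2)^2\log n .
\]
Put $J=\lfloor N_2r_2/12\rfloor$, which is at most $\frac12\mathbb EX$. The Paley--Zygmund inequality gives
\begin{equation}\label{PZ}
\mathbb P(X\ge J)\ge c/\log n .
\end{equation}

\smallskip
\textbf{Step 4. Independent copies.} Take the block \eqref{aux} with $\log^3n\le2^k<2\log^3n$, and insert independent random copies of $U_2$ in all of its wells. The new wells have disjoint outer discs in $D(0,1)$. Their radius and height are
\[
r=r_0^kr_2,\qquad m=c_0m_0^k/n,\qquad\text{where }r_0^k,\ m_0^k\ge(\log n)^{-C}.
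\]

Consider the integer multiples $x$ of $r/4$ in $[-\frac12,\frac12]$. There are at most $n^3$ of them, and each lies in the shadows of at least $2^k$ of the old wells. By \eqref{PZ}, the probability that the strip $|\re z-x|<r/8$ contains fewer than $J$ new centres is at most $\exp(-c\log^2n)$. So for some choice of the copies, every one of these disjoint strips contains at least $J$ new centres.

In each strip give $J$ centres the labels $1,\dots,J$, and forget the unlabelled wells. Every point of $[-\frac12,\frac12]$ is within $3r/8$ of the real part of a centre with any given label. We therefore have a block of type $(J,r,m)$. By \eqref{count},
\[
Jr^{t-1}m^s\ge cN_2r_2^t\,n^{-s}(\log n)^{-C}\ge cn^\varepsilon(\log n)^{-C}\longrightarrow\infty .
\]
Since also $J\to\infty$ and $m\to0$, any sufficiently large $n$ will do.
\end{proof}

\section{Subharmonic models}

\begin{definition}\label{model}
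A \emph{model} of order $\rho>0$ and period $\Lambda>1$ is a continuous subharmonic function $\psi\not\equiv0$ in $\C$ with
\[
\psi(\Lambda z)=\Lambda^\rho\psi(z),
\]
together with a partition of $\{\psi<0\}$ into at most countably many open $\Lambda$-invariant sets $\Omega_i$, called \emph{pits}. We require smooth $\Lambda$-invariant functions $\chi_i\ge0$ on $\C^*$ with the following properties.

(a) $\chi_i=1$ on $\Omega_i$, $\chi_i=0$ on the other pits, and $\psi>0$ on $\supp d\chi_i$.

(b) For all but finitely many $i$ we have $\chi_i(z)=\sum_{k\in\mathbb Z}\chi_i^0(\Lambda^{-k}z)$, where $\chi_i^0\ge0$ is smooth with compact support in $\C^*$ and $\psi>0$ on $\supp d\chi_i^0$.

We write $T_\psi(r)$ for the mean of $\psi^+$ on $|z|=r$, and $m_i(r)$ for the mean of $\psi^-\mathbf 1_{\Omega_i}$ on $|z|=r$.
\end{definition}

Since $\psi(0)=0$, the maximum principle gives $\psi^+\not\equiv0$. Hence $T_\psi(r)/r^\rho$ lies between two positive constants.

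\begin{proposition}\label{host}
Let $\rho>1/2$, $\tau\in\{0,1\}$ and $0<\alpha<1$, with $\alpha<\Pi(1+\tau\alpha)$. There is a model of order $\rho$ and period $e$ with pits $\Omega_1,\Omega_2,\dots$, in which every $\chi_i$ has the form (b) and is supported in $|\arg z-\pi|<\pi/4$, and which has the following property.

For each $i$ there are a compact set $S_i\subset\Omega_i$ and numbers $\vartheta_i,\eta_i>0$ with
\[
\vartheta_i^{\,\tau}\eta_i\ge c\,i^{-1/\alpha},
\]
such that every circle $|z|=R$ contains an arc of angle $\vartheta_i$ which lies in $\bigcup_{k\in\mathbb Z}e^kS_i$ and on which $\psi\le-\eta_iR^\rho$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The first family of wells.} Choose $\sigma$ with $\frac12<\sigma<\min(\rho,1)$. The function $u_1=(\re z^\sigma-1)^+$, formed with the principal branch, is continuous and subharmonic in $\C$. It vanishes in the unit disc and in a sector about the negative axis.

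Near the negative axis we use the coordinate $\zeta=\log(-z)$, in which the circles $|z|=R$ become vertical lines. In the $\zeta$-plane take the points $p_l$ of \eqref{pattern}, for all $l\in\mathbb Z$, with a number $r_*$ in place of $r_0$. Choose $r_*$ so small that the discs $\overline{D(p_l,40r_*)}$ lie inside this sector and inside $|\arg z-\pi|<\pi/4$. Let $F\subset\C^*$ be the image of the union of the discs $\overline{D(p_l,r_*)}$. It is invariant under $z\mapsto ez$.

Fix $z_0$ with $u_1(z_0)>0$. The open set $\C^*\setminus F$ is connected. So it has a smoothly bounded, relatively compact subdomain which contains $z_0$ and the images of the circles $|\zeta-p_l|=40r_*$ for $0\le\re p_l<1$. Let $g$ be the Green function of this subdomain with pole $z_0$, extended by $0$.

Take a small closed disc $\Delta$ about $z_0$ on which $u_1>0$, and $\varepsilon>0$ with $\varepsilon g<u_1$ on $\partial\Delta$. Put $u_2=u_1$ on $\Delta$ and $u_2=\max(u_1,\varepsilon g)$ elsewhere. This function is continuous and subharmonic, vanishes on $F$ and near $0$, and is $O(|z|^\sigma)$. Since $\sigma<\rho$, the series
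\[
u_0(z)=\sum_{k\in\mathbb Z}e^{k\rho}u_2(e^{-k}z)
\]
converges locally uniformly in $\C^*$, and $u_0(ez)=e^\rho u_0(z)$. In the coordinate $\zeta$, the function $u_0$ has a well at each $p_l$, of radius $r_*$ and height $m_*e^{\rho\re p_l}$, for some $m_*>0$. The shadows of these wells cover $\mathbb R$.

\smallskip
\textbf{Step 2. The tree.} Apply Proposition \ref{block} with $t=1+\tau\alpha$ and $s=\alpha$. It gives a block of type $(J,r,m)$ with
\begin{equation}\label{gain}
(r^\tau m)^\alpha\ge\frac1{J-1}.
\end{equation}

Declare the wells of Step 1 to be one \emph{active} class, of generation $0$. For $k=1,2,\dots$, insert the block in every active well of generation $k-1$. Each active class then gives rise to $J$ classes of generation $k$. Declare one of them \emph{final} and the other $J-1$ active.

There are $(J-1)^{k-1}$ final classes of generation $k$. The shadows of each of them cover $\mathbb R$. Their wells have radius $r_*r^k$, and those descended from $p_l$ have height $m_*m^ke^{\rho\re p_l}$. The outer disc of a final well is not touched by any later insertion of the block.

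\smallskip
\textbf{Step 3. The pits.} Consider a final well with centre $p$, radius $\varrho$ and height $\eta$. Insert in it the normalized function $\frac14\log^+(|\zeta|/0.8)$. On $D(p,\varrho)$ the result is $\frac\eta4\log^+(|\zeta-p|/0.8\varrho)$. Replace this, on the same disc, by
\[
\frac\eta4\log\frac{\max(|\zeta-p|,\,0.6\varrho)}{0.8\varrho}.
\]
Nothing changes for $|\zeta-p|\ge0.8\varrho$, so the function stays continuous and subharmonic. It is now negative on $D(p,0.8\varrho)$ and positive on $0.8\varrho<|\zeta-p|<\varrho$. On $\overline{D(p,0.6\varrho)}$ it equals $-\frac\eta4\log\frac43$.

The changes made in generation $k$ are at most $Cm^{k-1}|z|^\rho$, and $m<1$. So the process converges locally uniformly in $\C^*$ to a continuous subharmonic function $\psi$ with $\psi(ez)=e^\rho\psi(z)$. The singularity at $0$ is removable, with $\psi(0)=0$.

Number the final classes $i=1,2,\dots$ in order of generation. Let $\Omega_i$ be the union of the discs $D(p,0.8\varrho)$ of the $i$-th class. Outside these sets $\psi\ge0$. Each class has finitely many wells in one period. Let $\chi_i^0$ be the sum, over these wells, of cut-off functions equal to $1$ on $D(p,0.85\varrho)$ and supported in $D(p,0.95\varrho)$. Let $S_i$ be the union of the corresponding discs $\overline{D(p,0.6\varrho)}$. Then (a) and (b) hold.

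A vertical line through the shadow of a final well meets $D(p,0.6\varrho)$ in a segment longer than $\varrho/2$. So, if the $i$-th class has generation $k$, we may take $\vartheta_i=r_*r^k/2$ and $\eta_i=cm^k$. Finally $i\ge(J-1)^{k-2}$, and \eqref{gain} gives
\[
\vartheta_i^{\,\tau}\eta_i\ge c\,(J-1)^{-k/\alpha}\ge c\,i^{-1/\alpha}.\qedhere
\]
\end{proof}

\section{Entire functions with a given model}

\begin{proposition}\label{real}
Let $\psi$ be a model of order $\rho$ and period $\Lambda$. Attach a number $b_i\in\C$ to each pit, with repetitions allowed. There is an entire function $f$ such that, as $r\to\infty$,
\[
T(r,f)=T_\psi(r)+o(r^\rho),\qquad m(r,a,f)=\sum_{i:\,b_i=a}m_i(r)+o(r^\rho)\quad\text{for every }a\in\C .
\]
Moreover $\log|f(z)-b_i|\le\psi(z)+o(|z|^\rho)$ on $\bigcup_{k\ge0}\Lambda^kS$, for each compact $S\subset\Omega_i$.
\end{proposition}

\begin{proof}
In this proof constants may depend on the model and on the $b_i$. For an entire function $F$ put
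\[
[F]_k(z)=\Lambda^{-k\rho}\log|F(\Lambda^kz)| .
\]
We write $[F]\preceq u$ on an open set if $[F]_k\le u+o(1)$ locally uniformly there as $k\to\infty$.

\smallskip
\textbf{Step 1. Upper bounds.} For the finitely many $i$ excepted in (b), put $\tilde\chi_i=\theta\chi_i$. Here $\theta$ is smooth, $0\le\theta\le1$, $\theta=0$ on $|z|\le1$, and $\theta=1$ on $|z|\ge2$. By (a) and invariance, $\psi\ge c|z|^\rho$ on $\supp d\chi_i$, so $e^{-\psi}\bar\partial\tilde\chi_i\in L^2$.

For the other $i$, put $\tilde\chi_i=\sum_{k\ge k_i}\chi_i^0(\Lambda^{-k}z)$. On $\Lambda^k\supp d\chi_i^0$ we have $\psi\ge c_i\Lambda^{k\rho}$ with $c_i>0$. So we can take $k_i$ large enough that
\[
\tilde\chi_i=0\ \text{ on }D(0,i),\qquad |b_i\tilde\chi_i|\le2^{-i}|z|,\qquad \|e^{-\psi}b_i\bar\partial\tilde\chi_i\|_{L^2}\le2^{-i}.
\]

The function $g=\sum b_i\tilde\chi_i$ is smooth and $O(|z|)$. It equals $b_i$ on $\Omega_i$ outside a bounded set, and $e^{-\psi}\bar\partial g\in L^2$. Let $v$ be the solution of $\bar\partial v=\bar\partial g$ given by (F3). Then $f_0=g-v$ is entire.

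Apply the sub-mean value inequality to $|f_0|^2$ and $|f_0-b_i|^2$ on the discs $D(\Lambda^kz,\varepsilon\Lambda^k)$, and use the $L^2$ bound on $v$. Since $\psi$ is continuous and $\varepsilon$ is arbitrary, we get
\begin{equation}\label{upper}
[f_0]\preceq\psi^+\ \text{ on }\C^*,\qquad [f_0-b_i]\preceq\psi\ \text{ on }\Omega_i .
\end{equation}

\smallskip
\textbf{Step 2. A lower bound for the derivative.} Let $h$ be given by (F4). Every point is surrounded by a circle of bounded radius that avoids the exceptional discs. The maximum principle thus gives $[h]\preceq\psi$ on $\C^*$. The exceptional set has finite area, so $[h]_k\to\psi$ almost everywhere, by the Borel--Cantelli lemma. Fix a countable dense set $Z\subset\C^*$ of points where this convergence holds.

For $(\lambda_1,\lambda_2)$ in the unit bidisc put
\[
f=f_0+(\lambda_1+\lambda_2z)h,\qquad\text{so that}\qquad f'=f_0'+\lambda_1h'+\lambda_2(h+zh').
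\]
Then \eqref{upper} holds with $f$ in place of $f_0$. This proves the last assertion of the proposition.

We have $\max(|h'|,|h+zh'|)\ge|h|/(1+|z|)$. So, at any given point $z$, the parameters for which
\[
|f'(z)|<\frac{|h(z)|}{k(1+|z|)}
\]
form a set of measure at most $C/k^2$. Apply this at the points $\Lambda^kz$, with $z\in Z$. By the Borel--Cantelli lemma we can fix $(\lambda_1,\lambda_2)$ so that
\begin{equation}\label{lower}
\liminf_{k\to\infty}[f']_k(z)\ge\psi(z)\qquad\text{for all }z\in Z .
\end{equation}

\smallskip
\textbf{Step 3. The limits.} Fix any $a\in\C$, and put $w_k=[f-a]_k$. By \eqref{lower} and Cauchy's estimate,
\[
\liminf_{k\to\infty}\ \max_{\overline{D(z,\varepsilon)}}w_k\ge\psi(z)
\]
for $z\in Z$ and all small $\varepsilon>0$. By \eqref{upper} and (F5), every subsequence of $w_k$ has a further subsequence converging in $L^1_{\rm loc}(\C^*)$ to a subharmonic function $w$, and $\max_{\overline{D(z,\varepsilon)}}w\ge\psi(z)$. Upper semicontinuity gives $w\ge\psi$ on $Z$, and then everywhere.

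On the other hand, \eqref{upper} gives $w\le\psi^+$. Hence $w=\psi=\psi^+$ outside the pits. On $\Omega_i$, \eqref{upper} gives $w=\psi$ if $a=b_i$, and $w=0=\psi^+$ if $a\ne b_i$. So the limit does not depend on the subsequence, and
\[
w_k\to\psi^+-\sum_{i:\,b_i=a}\psi^-\mathbf 1_{\Omega_i},\qquad w_k^+\to\psi^+\qquad\text{in }L^1_{\rm loc}(\C^*).
\]

The circular means of $w_k$ and $w_k^+$ are convex in $\log r$. They therefore converge uniformly for $1\le r\le\Lambda$. Now $T(r,f)$ is the mean of $\log^+|f-a|$, up to $O(1)$, and $m(r,a,f)$ is the mean of $\log^+|f-a|-\log|f-a|$. The two asymptotic formulas follow.
\end{proof}

\begin{corollary}\label{exact}
Let $\psi$ be a model of order $\rho$, let the $a_j$ be distinct, and let $\delta_j>0$. Suppose that there are disjoint sets $I_j$ of pits with
\[
\sum_{i\in I_j}m_i(r)\ge\delta_jT_\psi(r)\qquad\text{for all }r>0\text{ and all }j .
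\]
Then some entire function of order $\rho$ has $\delta(a_j,f)=\delta_j$ for all $j$, and no other finite deficient value.
\end{corollary}

\begin{proof}
The ratio $\sum_{i\in I_j}m_i(r)/T_\psi(r)$ is periodic in $\log r$. Let $\Delta_j\ge\delta_j$ be its infimum. Multiply $\psi$ by $\delta_j/\Delta_j$ on the pits of $I_j$, and by $0$ on the pits that belong to no $I_j$.

The new function lies between $\psi$ and $\psi^+$. It equals $\psi$ outside the pits, and it is a nonnegative multiple of $\psi$ on each pit. Hence it is continuous and has the sub-mean value property at every point. It is a model with the same $T_\psi$. Apply Proposition \ref{real} to it, with $b_i=a_j$ for $i\in I_j$.
\end{proof}

\section{Proof of Theorems \ref{main2}, \ref{main3} and \ref{main4} (ii)}

By Lemma \ref{B}, the condition $\alpha<\Pi(1+\tau\alpha)$ of Proposition \ref{host} means $\alpha<\alpha_0$ when $\tau=1$. It means $\alpha<B(1)$ when $\tau=0$.

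\begin{proof}[Proof of Theorem \ref{main3}]
Take the model of Proposition \ref{host} with $\tau=1$. Then
\[
m_j(r)\ge\frac{\vartheta_j\eta_j}{2\pi}r^\rho\ge cj^{-1/\alpha}T_\psi(r).
\]
Apply Corollary \ref{exact} with $I_j=\{j\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4} (ii)]
Take the model of Proposition \ref{host} with $\tau=0$, and apply Proposition \ref{real} with $b_j=a_j$. Then $T(r,f)$ is comparable to $r^\rho$. Every circle $|z|=r$ contains a point with $\log|f(z)-a_j|\le-(\eta_j-o(1))r^\rho$. Hence $\beta(a_j,f)\ge c\eta_j\ge cj^{-1/\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Arrange the $\delta_j$ in nonincreasing order. Then $\delta_j\le Kj^{-1/\alpha}$, where $K=(\sum\delta_j^\alpha)^{1/\alpha}$. Fix $\varepsilon\in(0,\frac12)$ with
\[
(1+2\varepsilon)\sum\delta_j\le1-2\varepsilon .
\]

\textbf{Step 1. Two kinds of sheets.} Let $\psi_1(w)$ be the model of Proposition \ref{host} with $\rho=\tau=1$, multiplied by a positive constant so that $\psi_1(w)\le|w|/2$. Its $i$-th pit satisfies $m_i(r)\ge c_1i^{-1/\alpha}r$ for some $c_1>0$. Put
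\[
\Psi(w)=\begin{cases}\psi_1(w),&\re w\le0,\\ \max(\psi_1(w),\re w),&\re w\ge0.\end{cases}
\]
Since $\psi_1\ge0$ for $|\arg w|<3\pi/4$, we have $\Psi=\max(\psi_1,\re w)$ on that whole sector. Hence $\Psi$ is subharmonic. It has the same pits as $\psi_1$, and it equals $\re w$ for $|\arg w|\le\pi/3$. Also $\Psi^+\le(\re w)^++|w|/2$.

For a large integer $P$ put $Q=\lceil(KP/c_1)^\alpha\rceil$. Since $\alpha<1$, we can fix $P$ so that $Q\le\varepsilon P$. Divide the $z$-plane into the $P$ sectors $2\pi k/P\le\arg z\le2\pi(k+1)/P$. Put
\[
\psi(z)=\Psi(z^P)\ \text{ on $Q$ of the sectors},\qquad \psi(z)=\re z^P\ \text{ on the other $P-Q$}.
\]
Near the dividing rays both expressions equal $\re z^P$. So $\psi$ is continuous and subharmonic, and $\psi(e^{1/P}z)=e\,\psi(z)$.

A sector of the first kind inherits the pits and cut-off functions of $\psi_1$. A sector of the second kind has a single pit, $\{\re z^P<0\}$. For its $\chi$ we take a function of $\arg z$, zero outside the sector, which is $0$ for $|\arg z^P|\le\pi/6$ and $1$ for $|\arg z^P|\ge\pi/3$. Thus $\psi$ is a model of order $P$, and
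\[
T_\psi(r)\le\Bigl(\frac1\pi+\frac Q{2P}\Bigr)r^P\le\frac{1+2\varepsilon}{\pi}\,r^P .
\]

The pit of a sector of the second kind has $m(r)=r^P/(\pi P)$. The $i$-th pit of a sector of the first kind has $m(r)\ge c_1i^{-1/\alpha}r^P/P$. So the ratios $m/T_\psi$ for these pits are at least
\begin{equation}\label{room}
\frac1{(1+2\varepsilon)P}\qquad\text{and}\qquad\frac{c_1}{P}\,i^{-1/\alpha},
\end{equation}
respectively.

\smallskip
\textbf{Step 2. Distribution of the values.} To each $j\le Q$ assign the pits of $\lceil(1+2\varepsilon)P\delta_j\rceil$ sectors of the second kind. There are enough of them, because the total number needed is at most
\[
(1-2\varepsilon)P+Q\le P-Q .
\]
If $iQ<j\le(i+1)Q$ with $i\ge1$, then
\[
\delta_j\le K(iQ)^{-1/\alpha}\le\frac{c_1}{P}\,i^{-1/\alpha}.
\]
To these at most $Q$ indices assign, one each, the $i$-th pits of the $Q$ sectors of the first kind. By \eqref{room} the hypothesis of Corollary \ref{exact} holds. The corollary gives the required entire function, of order $P$.
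\end{proof}

\section{Notations and terminology}

\noindent\begin{tabular}{ll}
$\delta(a,f)$, $\beta(a,f)$ & deficiency and deviation, Definition 1.1\\
$\mathcal U$, $B$, $\Pi$, $\alpha_0$ & univalent class, spectra, critical exponent, Definition 1.2\\
$z_Q$, $\ell(Q)$, $M_u(Q)$ & data of a dyadic square, Corollary \ref{squares}\\
$\tau$ & $1$ for deficiencies, $0$ for deviations, Section 4\\
well, shadow, insertion & Definition 5.1\\
block of type $(J,r,m)$ & Definition 5.2\\
model, pit, $T_\psi$, $m_i$ & Definition \ref{model}
\end{tabular}

\end{document}
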